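# The minimax rate for panel regression with nonparametric two-way heterogeneity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a linear panel regression in which the confounder is an unknown smooth function of latent unit and time effects. Existing $\sqrt{NT}$ results assume that the latent effects can be recovered from the data. We determine what smoothness alone allows. For $N\asymp T$, Hölder smoothness $s$ and latent dimension $d$, the minimax rate for the slope is $\log N/N$ if $s\ge d$, $(\log N/N^3)^{s/(2s+d)}$ if $d/4<s<d$, and $N^{-2s/d}$ if $s<d/4$. Uniform $\sqrt{NT}$ estimation is therefore impossible at every smoothness level. We also obtain rates for panels with $T\gg N$ and for average treatment effects.

## 1. The problem and the results

### 1.1 Model

For $i\le N$ and $t\le T$ we observe
$$
Y_{it}=\beta X_{it}+f(\alpha_i,\gamma_t)+\varepsilon_{it},\qquad X_{it}=g(\alpha_i,\gamma_t)+u_{it}. \tag{1}
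$$
Put $n=NT$. Transposing if necessary, let $N\le T$. We assume $T\asymp N^\kappa$ for a fixed $\kappa\ge1$.

Fix $s,L>0$ and $d\ge1$, and put $\nu=s/d$ and $\ell=\lceil s\rceil-1$. The ball $\mathcal H^s(L)$ consists of the functions on $[0,1]^{2d}$ whose derivatives of order at most $\ell$ are bounded by $L$, and whose derivatives of order $\ell$ are $(s-\ell)$-Hölder with constant $L$. The class $\mathcal P$ consists of the laws (1) such that:

- $|\beta|\le1$ and $f,g\in\mathcal H^s(L)$.
- The $\alpha_i,\gamma_t\in[0,1]^d$ are arbitrary and unobserved.
- The pairs $(u_{it},\varepsilon_{it})$ are independent and centered, with $Eu_{it}\varepsilon_{it}=0$, $Ee^{u_{it}^2/4}\le2$ and $Ee^{\varepsilon_{it}^2/4}\le2$.
- The unknown error variances do not depend on $(i,t)$, and $Eu_{it}^2\ge1/2$.

The minimax risk is $\mathcal R=\inf_{\hat\beta}\sup_{\mathcal P}E|\hat\beta-\beta|$. Throughout, $N$ is large, and the constants $c,C$ depend only on $s,d,L$ and the relation $T\asymp N^\kappa$.

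### 1.2 Previous results

*Boundedly many factors.* Suppose the two heterogeneity matrices have bounded rank. Zhu (2019) attains $(NT)^{-1/2}$ under Gaussian errors, with no condition on factor strength. Armstrong, Weidner and Zeleneev (2022) attain $1/\min(N,T)$ under much weaker conditions on errors and regressors. So for $N\asymp T$, boundedly many weak factors do not affect the rate.

*Smooth heterogeneity.* Freeman and Weidner (2023) prove slower-than-parametric rates for least squares with a growing number of factors. Zeleneev (2026) obtains rates such as $(\log N/N)^{1/3}$ in a network version, which also allows regressors without idiosyncratic variation.

The rate $(NT)^{-1/2}$ is known under additional assumptions that make the latent effects recoverable. The grouped estimator of Freeman and Weidner needs informative proxies. Beyhum and Mugnier (2025) assume injective moments. Freeman and Kristensen (2026) use finitely many eigenfunctions as proxies. Chen and Freeman (2026) impose detectability conditions.

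*Matrix estimation.* For $N=T$ and $d=1$, Gao, Lu and Zhou (2015) show that the minimax mean squared error for a Hölder graphon matrix is $N^{-2s/(s+1)}+\log N/N$. This is also the error that the usual product-of-errors argument gives for an orthogonal estimator of $\beta$. Their lower bound does not apply to a scalar parameter.

To my knowledge, the minimax rate in (1) was not known for any $s$ and $d$. Nor was it known whether sufficient smoothness gives the rate $(NT)^{-1/2}$.

### 1.3 New results

**Theorem 1.** If $N\asymp T$, then
$$
\mathcal R\asymp
\begin{cases}
\log N/N, & s\ge d,\\
(\log N/N^3)^{s/(2s+d)}, & d/4<s<d,\\
N^{-2s/d}, & s<d/4.
\end{cases}
$$
At $s=d/4$, we have $N^{-1/2}\lesssim\mathcal R\lesssim N^{-1/2}(\log N)^{1/6}$.

For $d=1$ and $s<1$, these rates are polynomially faster than the product-of-errors bound. The first two cases of Theorem 1 are the case $\kappa=1$ of the next theorem.

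**Theorem 2.** Let $1\le\kappa<4\nu$.

- **(I)** If $\kappa<1/\nu$, then $\mathcal R\asymp\big(\log N/(N^2T)\big)^{s/(2s+d)}$.
- **(II)** If $1/\nu\le\kappa<1+1/(2\nu)$, then $\mathcal R\asymp\log N/N$.
- **(III)** If $\kappa\ge1+1/(2\nu)$, then $n^{-2s/(4s+d)}\lesssim\mathcal R\lesssim(\log N/n)^{2s/(4s+d)}$.

The lower bounds hold even with Gaussian errors and i.i.d. uniform latent effects. The upper bound in (II) also holds when the error variances depend on $(i,t)$.

For example, let $s=2$ and $d=1$. The rate is $\log N/N$ for $\kappa<5/4$. It is $(NT)^{-4/9}$, up to a logarithm, for $5/4\le\kappa<8$.

Call an interval *honest* if it has 95% coverage throughout $\mathcal P$. By Markov's inequality, each upper bound gives an honest interval with length of the same order.

**Corollary 3.**

(a) For every $s,d,\kappa$, no estimator is $\sqrt{NT}$-consistent uniformly over $\mathcal P$.

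(b) Let $N\asymp T$. Take any law with independent standard normal errors, $|\beta|\le1/2$, and $f,g\in\mathcal H^s(L/2)$ that do not depend on the last coordinates of $\alpha$ and $\gamma$. Under this law, every honest interval has length at least $c\log N/N$ with probability at least $0.65$.

Thus the recoverability assumptions in the literature cannot be replaced by smoothness. Merely allowing for one overlooked latent dimension rules out intervals of parametric length. Section 6 proves that $\log N/N$ is also the minimax rate for average treatment effects in regime (II).

### 1.4 Method

The starting point is the key observation of Zhu (2019, Theorem 6 and Lemma 7). The slope is a ratio of noise covariances, and the noise absorbed by a fitted projection is nearly deterministic. What matters is therefore only the signal that the projection misses, and this can be much smaller than the error in estimating the signal. Zhu uses this for principal components. We use it for a family of subspaces indexed by all possible latent positions.

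The lower bounds, like Zhu's, hide a change in $\beta$ in an undetectable nuisance. Here the nuisance must have polynomially many weak factors. We use random-sign priors as in Robins et al. (2009) and a conditional second moment method as in Banks et al. (2016). The case $s\le d/4$ adapts the moment matching of Wang et al. (2008).

We use four standard facts. Here $\zeta$ is a vector of independent uniform signs, and $\|\cdot\|$ is the operator or Euclidean norm.

**(F1)** (Hanson–Wright; Rudelson and Vershynin, 2013.) Let $v$ have independent, centered, uniformly sub-Gaussian coordinates. Then $|v^\top Av-Ev^\top Av|\le C(\|A\|_F\sqrt x+\|A\|x)$ with probability at least $1-2e^{-x}$. If $A$ has zero diagonal, then $Ee^{x\zeta^\top A\zeta}\le e^{Cx^2\|A\|_F^2}$ for $|x|\le c/\|A\|$.

**(F2)** (Boucheron, Lugosi and Massart, 2013, Theorem 6.10.) If $F$ is convex and 1-Lipschitz, then $P(F(\zeta)>EF(\zeta)+y)\le e^{-y^2/8}$ for $y>0$.

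**(F3)** (Tropp, 2012, Theorem 1.5.) For fixed $k\times k$ matrices $B_t$, we have $P(\|\sum_t\zeta_tB_t\|\ge y)\le2ke^{-y^2/(2v)}$, where $v=\max(\|\sum B_tB_t^\top\|,\|\sum B_t^\top B_t\|)$.

**(F4)** (Mehler's formula.) Let $h_j$ be the orthonormal Hermite polynomials. The density of $N(\sqrt\rho\,w,1-\rho)$ relative to $N(0,1)$ is $\sum_j\rho^{j/2}h_j(w)h_j(\cdot)$. Moreover,
$$
\sum_j\rho^jh_j(w)h_j(w')=(1-\rho^2)^{-1/2}\exp\frac{2\rho ww'-\rho^2(w^2+w'^2)}{2(1-\rho^2)}.
$$

## 2. Upper bounds

Regard $X$ and $Y$ as vectors in $\mathbb R^n$. Write $Z=(X,Y)=F+V\in\mathbb R^{n\times2}$, where $F=EZ$. The columns of $F$ are the values of $g$ and $f+\beta g$. The rows of $V$ are $(u_{it},\beta u_{it}+\varepsilon_{it})$. With $\Sigma=n^{-1}EV^\top V$, we have $\Sigma_{12}=\beta\Sigma_{11}$ and $\Sigma_{11}\ge1/2$.

Let $\mathcal F$ be a deterministic family of at most $e^H$ orthogonal projections on $\mathbb R^n$, all of the same rank $r\le n/2$, where $H\ge1$. Define
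$$
\hat\Sigma_P=Z^\top(I-P)Z,\qquad \hat P\in\arg\min_{P\in\mathcal F}\operatorname{tr}\hat\Sigma_P .
$$
Let $\hat\beta$ be $(\hat\Sigma_{\hat P})_{12}/(\hat\Sigma_{\hat P})_{11}$ truncated to $[-1,1]$, with $0/0=0$.

**Lemma 1.** Put $a=\min_{P\in\mathcal F}\|(I-P)F\|_F$. Then
$$
E|\hat\beta-\beta|\le C\,(a^2+\sqrt{rH}+H+\sqrt n)/n.
$$
If the variances depend on $(i,t)$, the same bound holds with $Cr/n$ added.

*Proof.* Put $a_P=\|(I-P)F\|_F$. For $x\ge1$, put $\Delta=x(\sqrt{rH}+H+\sqrt n)$. Apply (F1) to the two columns of $V$ and to their sum, and apply the sub-Gaussian tail bound to linear forms. By a union bound, with probability at least $1-Ce^{-x}$, for all $P\in\mathcal F$,
$$
\|V^\top V-n\Sigma\|+\|V^\top PV-r\Sigma\|\le C\Delta,\qquad \|F^\top(I-P)V\|\le Ca_P\sqrt{xH}.
$$
On this event,
$$
\|\hat\Sigma_P-(n-r)\Sigma-F^\top(I-P)F\|\le a_P^2/4+C\Delta. \tag{2}
$$
Take traces, and compare $\hat P$ with a projection attaining $a$. The term $(n-r)\operatorname{tr}\Sigma$ cancels, so $a_{\hat P}^2\le3a^2+C\Delta$. By (2),
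$$
\|\hat\Sigma_{\hat P}-(n-r)\Sigma\|\le\Delta':=C(a^2+\Delta).
$$
If $\Delta'\le n/8$, then $(\hat\Sigma_{\hat P})_{11}\ge n/8$, and so $|\hat\beta-\beta|\le16\Delta'/n$. Otherwise this inequality holds by truncation. Integrating over $x$ proves the first claim.

With unequal variances, $\|EV^\top PV-r\Sigma\|\le Cr$. The same proof then works with $r$ added to $\Delta$. ∎

**The families.** Split $[0,1]^d$ into $k=M^d$ equal cubes, where $k\le cN$. The piecewise polynomials of degree at most $\ell$ form a space of dimension $k\binom{\ell+d}{d}$.

Fix a grid in $[0,1]^d$ of mesh $n^{-1/\min(s,1)}$. For each $N$-tuple $\tilde\alpha$ of grid points, evaluate the piecewise polynomials at $\tilde\alpha$. Enlarge the resulting subspace of $\mathbb R^N$, if necessary, to a subspace $U(\tilde\alpha)$ of dimension exactly $k\binom{\ell+d}{d}$. Define $U(\tilde\gamma)\subset\mathbb R^T$ in the same way. We use the projections onto two families of subspaces:

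- all $U(\tilde\alpha)\otimes U(\tilde\gamma)$, for which $r\asymp k^2$ and $H\asymp T\log N$;
- all $U(\tilde\alpha)\otimes\mathbb R^T$, for which $r\asymp kT$ and $H\asymp N\log N$.

Rounding the true latent effects to the grid changes each entry of $F$ by at most $C/n$. Taylor expansion on each product of cubes then has error at most $CM^{-s}$. Hence $a^2/n\le C(k^{-2\nu}+n^{-2})$ for both families. Lemma 1 gives
$$
\mathcal R\lesssim k^{-2\nu}+k\sqrt{\frac{\log N}{N^2T}}+\frac{\log N}{N}, \tag{3}
$$
$$
\mathcal R\lesssim k^{-2\nu}+\sqrt{\frac{k\log N}{n}}+\frac{\log N}{T}. \tag{4}
$$

The following choices, all satisfying $k\le cN$, prove the upper bounds in Theorems 1 and 2.

- In (I), and when $\kappa=1$ and $\nu=1/4$, use (3) with $k\asymp(N^2T/\log N)^{1/(4\nu+2)}$.
- In (II), use (3) with $k\asymp\sqrt T$. Here $r/n\lesssim1/N$, so unequal variances are allowed.
- In (III), use (4) with $k\asymp(n/\log N)^{1/(4\nu+1)}$.
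- When $\kappa=1$ and $\nu<1/4$, use (3) with $k\asymp N$.

## 3. Lower bounds: the construction

### 3.1 A smooth feature map

From now on $k=M^d$, where $M\ge4$ is a power of two.

**Lemma 2.** There is a smooth map $\phi:[0,1]^d\to\mathbb R^k$ with the following properties, where $\alpha$ is uniform.

1. Every value of $\phi$ is a unit vector with at most $2^d$ nonzero coordinates. Every standard basis vector is a value of $\phi$.
2. $P(\phi_a(\alpha)\ne0)\le2^d/k$ for each coordinate $a$.
3. $E\phi(\alpha)\phi(\alpha)^\top=I/k$, and $-\phi(\alpha)$ has the same law as $\phi(\alpha)$.
4. Every derivative of $\phi$ of order $j$ has $\ell_1$ norm at most $C_jM^j$.

*Proof.* Choose a smooth $\vartheta:[0,1]\to\mathbb R$ that equals $0$ near $0$, equals $\pi/2$ near $1$, and satisfies $\int_0^1\sin2\vartheta=0$. To find one, take two functions with this boundary behavior that equal $\pi/4$ and $-\pi/4$ on $[1/8,7/8]$. Then apply the intermediate value theorem to their convex combinations.

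Let $d=1$. Extend the standard basis $e_0,\dots,e_{M-1}$ by $e_{j+M}=-e_j$. For $2Mx=j+y$, with $j$ an integer and $0\le y<1$, set
$$
\phi(x)=\cos\vartheta(y)\,e_j+\sin\vartheta(y)\,e_{j+1}.
$$
This map is smooth, and $\phi(x+1/2)=-\phi(x)$. Each coordinate is supported on four of the $2M$ subintervals of $[0,1]$ and has second moment $1/M$. Cross moments vanish because $\int\sin2\vartheta=0$. The remaining properties are immediate. For general $d$, take tensor products. ∎

For a $k\times k$ matrix $\Theta$ with bounded entries, put
$$
w(\alpha,\gamma)=\phi(\alpha)^\top\Theta\,\phi(\gamma),\qquad W_{it}=w(\alpha_i,\gamma_t).
$$
The derivatives of $w$ of order $j$ are $O(M^j)$. Interpolating between orders $\ell$ and $\ell+1$ gives $w\in\mathcal H^s(CM^s)$. If the entries of $\Theta$ are signs, then $|w|\le2^d$.

### 3.2 Two hypotheses

Put $Z^\pm=(X\pm Y)/\sqrt2$. Under the null law $Q$, all entries of $Z^+$ and $Z^-$ are independent $N(0,1)$. This is model (1) with $\beta=0$ and $f=g=0$.

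Fix $0<\rho\le1/4$. Under the alternative, given $W$, the entries are independent with
$$
Z^+_{it}\sim N(\sqrt\rho\,W_{it},\,1-\rho),\qquad Z^-_{it}\sim N(0,1).
$$
Then $X_{it}$ and $Y_{it}$ have mean $\sqrt{\rho/2}\,W_{it}$, variance $1-\rho/2$ and covariance $-\rho/2$. This is model (1) with independent Gaussian errors and
$$
\beta=\beta_1:=-\frac{\rho}{2-\rho},\qquad g=\sqrt{\rho/2}\;w,\qquad f=(1-\beta_1)g.
$$
It lies in $\mathcal P$ provided that
$$
\rho\le c_0k^{-2\nu}, \tag{5}
$$
where $c_0$ is any sufficiently small constant.

Let $P_1$ be the mixture of these alternatives under a prior on $(\Theta,\alpha,\gamma)$. Our goal is
$$
\mathrm{TV}(P_1,Q)\le1/4. \tag{6}
$$
Since $|\beta_1|\ge\rho/2$, conditions (5) and (6) have two consequences.

- Every estimator errs by at least $\rho/4$ with probability at least $3/8$ under some law in $\mathcal P$. In particular, $\mathcal R\gtrsim\rho$.
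- Under $Q$, every honest interval contains both $0$ and $\beta_1$ with probability at least $1-0.05-0.05-0.25=0.65$.

### 3.3 Reduction to an overlap

In this subsection and in Section 4, the latent effects are i.i.d. uniform. Put
$$
m_1=N/k,\qquad m_2=T/k,\qquad \tau=\frac{\rho}{1-\rho^2},\qquad \lambda=\frac{n\tau^2}{k}.
$$
Assume that $m_1\ge N^\delta$ for a fixed $\delta>0$. We use two priors for $\Theta$.

- **Hadamard prior:** $\Theta$ is a fixed sign matrix with $\Theta\Theta^\top=\Theta^\top\Theta=kI$. One exists because $k$ is a power of two.
- **Random-sign prior:** the entries of $\Theta$ are independent uniform signs.

Let $\Phi$ and $\Psi$ have rows $\phi(\alpha_i)^\top$ and $\phi(\gamma_t)^\top$, so that $W=\Phi\Theta\Psi^\top$. Let $\mathcal D_1$ be the event that each column of $\Phi$ has at most $2^{d+1}m_1$ nonzero entries. Define $\mathcal D_2$ likewise from $\Psi$ and $m_2$. By Chernoff's bound, $P(\mathcal D_j^c)\le ke^{-cm_j}\to0$.

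Write $i\sim j$ if the supports of $\phi(\alpha_i)$ and $\phi(\alpha_j)$ intersect. On $\mathcal D_1$, each $i$ has at most $Cm_1$ such neighbors. The matrix $K=\Phi\Phi^\top$ has unit diagonal, and $|K_{ij}|\le1\{i\sim j\}$. Bounding the norm by row sums, and arguing likewise for $\Psi$,
$$
\|\Phi\|^2\le Cm_1\ \text{ on }\mathcal D_1,\qquad \|\Psi\|^2\le Cm_2\ \text{ on }\mathcal D_2. \tag{7}
$$

Primes denote an independent copy drawn from the prior. Write $E_j[\xi]=E[\xi\,1_{\mathcal D_j\cap\mathcal D_j'}]$, and write $E_*$ when all four events are imposed. Define
$$
\mathcal Z=E_*\exp\{\tau\langle W,W'\rangle-n\tau^2/2\}.
$$

**Lemma 3.** Under either prior, if $\lambda$ is below a sufficiently small constant and $\mathcal Z\le1.01$, then (6) holds.

*Proof.* We first show that $\|W\|_F^2$ is close to $n$.

Under the Hadamard prior, $\int w^2\,d\alpha=\int w^2\,d\gamma=1$ identically. The variables $W_{it}^2-1$ are therefore bounded, centered and pairwise uncorrelated. So $\|W\|_F^2$ has mean $n$ and variance at most $Cn\le Cn^2/k^2$.

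Under the random-sign prior, condition on latent effects in $\mathcal D_1\cap\mathcal D_2$. Then $\|W\|_F^2$ is a quadratic form in signs with the positive semidefinite matrix $\Psi^\top\Psi\otimes\Phi^\top\Phi$. This matrix has trace $n$ and norm at most $Cm_1m_2$. So the mean is $n$, and the variance is at most $Cnm_1m_2=Cn^2/k^2$.

In both cases, for a large constant $C_1$, the event
$$
\mathcal G=\mathcal D_1\cap\mathcal D_2\cap\{\|W\|_F^2\ge n-C_1n/k\}
$$
has probability at least $0.99$.

Let $\mathcal L_W$ be the likelihood ratio of the alternative given $W$ with respect to $Q$. By (F4),
$$
\log E_Q[\mathcal L_W\mathcal L_{W'}]=-\frac n2\log(1-\rho^2)+\tau\langle W,W'\rangle-\frac{\rho\tau}2\big(\|W\|_F^2+\|W'\|_F^2\big).
$$
Both $-\log(1-\rho^2)$ and $\rho\tau$ equal $\tau^2+O(\tau^4)$. Also $n\tau^4=\lambda^2k^2/n\le\lambda$. On $\mathcal G\cap\mathcal G'$, the right side is therefore at most $\tau\langle W,W'\rangle-n\tau^2/2+C\lambda$.

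Let $\bar{\mathcal L}$ be the prior expectation of $1_{\mathcal G}\mathcal L_W$. Then $E_Q\bar{\mathcal L}\ge0.99$ and $E_Q\bar{\mathcal L}^2\le e^{C\lambda}\mathcal Z\le1.02$. Hence $E_Q|\bar{\mathcal L}-1|\le0.2$. The discarded mass is at most $0.01$, which proves (6). ∎

## 4. Bounding the overlap

Put $A=\Phi^\top\Phi'$ and $B=\Psi^\top\Psi'$. Define
$$
S_1=\|A\|_F^2-N=\sum_{i\ne j}K_{ij}K'_{ij},\qquad U_1=\#\{(i,j):i\ne j,\ i\sim j,\ i\sim' j\}.
$$
Define $S_2=\|B\|_F^2-T$ and $U_2$ in the same way from the time effects. Then $|S_j|\le U_j$, and $U_1\le CNm_1$ on $\mathcal D_1$.

**Lemma 4.** For $j=1,2$:

(a) $E_je^{xU_j}\le\exp\{Cm_j(e^{Cxm_j}-1)\}$ for all $x\ge0$.

(b) $E_je^{x|S_j|}\le e^{Cxm_j}$ for $0\le x\le c/m_j$.

(c) $E_2e^{x\|B\|^2}\le(3k)^{Cxm_2}$ for $0\le x\le c/m_2$.

*Proof.* We prove (a) and (b) for $j=1$. The other case is identical.

(a) Fix $\alpha$ in $\mathcal D_1$, and let $\bar m=Cm_1$ bound the number of neighbors. Drop the event $\mathcal D_1'$ and reveal the $\alpha_i'$ in order. Write $U_1=2\sum_iI_i$, where $I_i$ counts the $l<i$ with $l\sim i$ and $l\sim'i$.

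We have $0\le I_i\le\bar m$. By Lemma 2, the mean of $I_i$ given the past is at most $4^d\bar m/k$. By convexity,
$$
E[e^{2xI_i}\mid\text{past}]\le1+\frac{4^d}k(e^{2x\bar m}-1).
$$
Multiplying these $N$ bounds proves (a).

(b) Multiply each $\phi(\alpha_i)$ by an independent sign $\zeta_i$. This preserves the joint law and leaves all supports unchanged. It turns $S_1$ into $\zeta^\top\Gamma\zeta$, where $\Gamma_{il}=K_{il}K'_{il}1\{i\ne l\}$.

On $\mathcal D_1$, we have $\|\Gamma\|\le Cm_1$ and $\|\Gamma\|_F^2\le U_1$. By (F1) and (a),
$$
E_1e^{c|S_1|/m_1}\le2E_1e^{CU_1/m_1^2}\le C.
$$
For $\xi\ge0$ and $0<p\le1$, Hölder's inequality gives $E_1\xi^p\le(E_1\xi)^p$. This proves (b).

(c) Insert signs in $B=\sum_t\phi(\gamma_t)\phi(\gamma_t')^\top$. By (7), the parameter $v$ in (F3) is at most $\bar v=Cm_2$. Integrating the tail gives $E_2e^{\|B\|^2/(4\bar v)}\le1+2k$. Conclude as in (b). ∎

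The next proposition handles regimes (II) and (III).

**Proposition 5.** Under the Hadamard prior, (6) holds if
$$
\omega:=\lambda\exp\{(4^d+1)N\tau\}
$$
is below a sufficiently small constant.

*Proof.* Fix $\alpha,\alpha'$ in $\mathcal D_1\cap\mathcal D_1'$. For $v\in\mathbb R^N$, define
$$
G_v(\gamma,\gamma')=\sum_iv_i\,w(\alpha_i,\gamma)\,w(\alpha_i',\gamma').
$$
Put $G=G_{(1,\dots,1)}$. Let $\|\cdot\|_p$ be the $L^p$ norm for uniform $(\gamma,\gamma')$. Lemma 2 and $\Theta\Theta^\top=kI$ give $\int w(\alpha_i,\gamma)w(\alpha_j,\gamma)\,d\gamma=K_{ij}$. Thus
$$
\|G_v\|_2^2=\sum_{i,j}v_iv_jK_{ij}K_{ij}'\le Cm_1\|v\|^2,\qquad \|G\|_2^2=N+S_1. \tag{8}
$$

Now $\langle W,W'\rangle=\sum_tG(\gamma_t,\gamma_t')$ is a sum of i.i.d. symmetric variables bounded by $4^dN$. Drop the events $\mathcal D_2,\mathcal D_2'$ and use $\cosh y\le1+y^2/2+y^4e^{|y|}$. This gives
$$
\mathcal Z\le E_1\exp\Big\{\tfrac12T\tau^2S_1+T\tau^4e^{4^dN\tau}\|G\|_4^4\Big\}. \tag{9}
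$$

To bound the quartic term, insert signs as in Lemma 4. This replaces $G$ by $G_\zeta$. We have $\|G_v\|_\infty^2\le CN\|v\|^2$, so (8) yields $\|G_v\|_4^4\le CNm_1\|v\|^4$. Hence the seminorm $v\mapsto\|G_v\|_4$ is $\Lambda$-Lipschitz, with $\Lambda^4=CNm_1$. The fourth moment formula for sums of signs gives $E_\zeta\|G_\zeta\|_4^4\le CN^2$.

Put $\xi=(\|G_\zeta\|_4-E_\zeta\|G_\zeta\|_4)_+/\Lambda$. By (F2), $E_\zeta e^{\xi^2/16}\le2$. Also $\xi\le\|\zeta\|=\sqrt N$. Therefore
$$
\|G_\zeta\|_4^4\le CN^2+C\Lambda^4\xi^4\le CN^2m_1(1+\xi^2).
$$
Since $T\tau^4N^2m_1=\lambda(N\tau)^2\le\lambda e^{N\tau}$, the quartic term in (9) is at most $C\omega(1+\xi^2)$.

Finally, $T\tau^2=\lambda/m_1$. For small $\omega$, Cauchy–Schwarz, Lemma 4(b) and Jensen's inequality give
$$
\mathcal Z\le\big(E_1e^{\lambda|S_1|/m_1}\big)^{1/2}\big(E_1E_\zeta e^{C\omega(1+\xi^2)}\big)^{1/2}\le e^{C\omega}.
$$
As $\lambda\le\omega$, Lemma 3 applies. ∎

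In regime (I), $N\tau$ grows polynomially, so we need the randomness of $\Theta$ as well.

**Proposition 6.** Put $b=\tau^2Nm_1m_2$ and $\eta=\tau m_1m_2$. There is $c_\delta>0$ such that, under the random-sign prior, (6) holds whenever
$$
m_1\ge N^\delta,\qquad \eta\le N^{-\delta},\qquad 1\le b\le c_\delta\log N.
$$

*Proof.* Note that $\lambda=b/m_1\to0$. Fix latent effects satisfying all four events. With $\theta=\operatorname{vec}\Theta$ and $\Omega=B\otimes A$,
$$
\langle W,W'\rangle=\theta^\top\Omega\theta',\qquad \|\Omega\|_F^2=(N+S_1)(T+S_2).
$$
By (7), $\|A\|\le Cm_1$ and $\tau\|\Omega\|\le C\eta\le1/2$.

Since $\cosh y\le e^{y^2/2}$, replacing first $\theta$ and then $\theta'$ by standard Gaussian vectors can only increase $Ee^{\tau\theta^\top\Omega\theta'}$. Using $-\log(1-y)\le y+y^2$ on $[0,1/2]$, we get
$$
E_{\theta,\theta'}e^{\tau\theta^\top\Omega\theta'}\le\det(I-\tau^2\Omega^\top\Omega)^{-1/2}\le\exp\big\{\tfrac12\tau^2\|\Omega\|_F^2(1+\tau^2\|\Omega\|^2)\big\}.
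$$
After subtracting $n\tau^2/2$, the exponent is at most
$$
\tau^2\big(T|S_1|+N|S_2|+U_1U_2\big)+Cn\tau^4m_1^2\|B\|^2.
$$
Split the product term as
$$
U_1U_2\le U_1m_2^2/\eta+CNm_1(U_2-m_2^2/\eta)_+.
$$
For a constant $C_2\ge1$, the exponent is then at most
$$
\frac{\lambda|S_1|}{m_1}+\frac{\lambda|S_2|}{m_2}+\frac{\eta U_1}{m_1^2}+\frac{C_2b}{m_2}\Big(U_2-\frac{m_2^2}\eta\Big)_++\frac{C_2b^2}{m_1m_2}\|B\|^2.
$$
Call these five terms $J_1,\dots,J_5$. By Hölder's inequality, it suffices to show $E_*e^{5J_l}\le1+o(1)$ for each $l$.

- For $l=1,2$, Lemma 4(b) gives the bound $e^{C\lambda}\to1$.
- For $l=3$, Lemma 4(a) gives $e^{C\eta}\to1$.
- For $l=5$, Lemma 4(c) gives $(3k)^{Cb^2/m_1}\to1$.

For $l=4$, use $e^{y_+}\le1+e^y$ and Lemma 4(a):
$$
E_*e^{5J_4}\le1+\exp\{-m_2(5C_2b/\eta-Ce^{Cb})\}.
$$
Here $b/\eta\ge N^\delta$, while $e^{Cb}\le N^{\delta/2}$ if $c_\delta$ is small. So this bound also tends to one. Thus $\mathcal Z\le1+o(1)$, and Lemma 3 applies. ∎

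## 5. Completing the lower bounds

In each case we verify (5) and (6), which give $\mathcal R\gtrsim\rho$. The constant $c_1>0$ is sufficiently small.

**Regime (I).** Take $k\asymp(N^2T/\log N)^{1/(4\nu+2)}$ and $\rho=c_1k^{-2\nu}$. Since $\kappa<4\nu$, the ratio $m_1$ grows polynomially. Also
$$
b=\frac{\tau^2N^2T}{k^2}\asymp c_1^2\log N,\qquad \eta^2=\frac{bT}{k^2}=N^{-2(1-\nu\kappa)/(2\nu+1)+o(1)}.
$$
Since $\nu\kappa<1$, we can fix $\delta$ independently of $c_1$. For small $c_1$, Proposition 6 applies.

**Regime (II).** Take $\rho=c_1\log N/N$ and the largest admissible $k$ satisfying (5). Then $k=N^{1/(2\nu)+o(1)}$. The inequalities $1/\nu\le\kappa<4\nu$ force $\nu>1/2$, so $m_1$ grows polynomially. Since $\tau\le2\rho$,
$$
\omega\le N^{\kappa-1-1/(2\nu)+2(4^d+1)c_1+o(1)}\to0
$$
for small $c_1$. Proposition 5 applies.

**Regime (III).** Take $k\asymp n^{1/(4\nu+1)}$ and $\rho=c_1k^{-2\nu}$. Again $m_1$ grows polynomially, because $\kappa<4\nu$. We have $\lambda\le Cc_1^2$. The condition $\kappa\ge1+1/(2\nu)$ gives $N\tau\le C$. So $\omega\le Cc_1^2$, and Proposition 5 applies. This completes Theorem 2. ∎

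**The case $N\asymp T$ and $s\le d/4$.** Take $k\ge T$ with $k\asymp T$. By Lemma 2, choose deterministic latent effects such that the $\phi(\alpha_i)$ are distinct basis vectors, and likewise the $\phi(\gamma_t)$. Then $W$ is a submatrix of $\Theta$.

Fix an integer $q>1/\nu$. Draw the entries of $\Theta$ independently from a finitely supported law whose first $q$ moments match those of $N(0,1)$. Gauss–Hermite quadrature provides such a law. Put $\rho=c_1k^{-2\nu}$.

By (F4), the chi-square divergence for one entry of $Z^+$ is
$$
\sum_{j>q}\rho^j\big(Eh_j(\Theta_{11})\big)^2\le(2\rho)^{q+1}E\sum_j2^{-j}h_j(\Theta_{11})^2\le C\rho^{q+1}.
$$
The entries are independent and $n\rho^{q+1}\to0$, so (6) holds. Thus $\mathcal R\gtrsim N^{-2s/d}$, which completes Theorem 1. ∎

**Proof of Corollary 3.** (a) Choose $s'\ge s$ with $\kappa<4s'/d$. For small $L'$, we have $\mathcal H^{s'}(L')\subset\mathcal H^s(L)$. In each of the three regimes for $s'$, the construction has $\sqrt n\,\rho\to\infty$. Now use the first consequence of (6).

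(b) Denote the given parameters by $\beta_0,f_0,g_0$, and hold the first $d-1$ latent coordinates fixed. Build the hypotheses of regime (II) from the last coordinates alone, with dimension one, smoothness $\max(s,1)$ and a small Hölder radius. Apply to both hypotheses the fixed transformation
$$
X^*=X+g_0,\qquad Y^*=Y+\beta_0X^*+f_0.
$$
The null becomes the given law. The alternatives have slope $\beta_0+\beta_1$ and functions $g_0+g$ and $f_0+f-\beta_1g_0$, so they lie in $\mathcal P$. Total variation is unchanged. Now use the second consequence of (6). ∎

## 6. Average treatment effects

Treatment effects under latent two-way confounding are studied by Abadie et al. (2024), Athey and Imbens (2025), and Deaner et al. (2025). Our construction also gives the minimax rate for the effect averaged over the whole panel.

Suppose the observed pairs $(D_{it},Y_{it})\in\{0,1\}\times[0,1]$ are independent, with
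$$
P(D_{it}=1)=p(\alpha_i,\gamma_t)\in[1/4,3/4],\qquad E[Y_{it}\mid D_{it}=j]=\mu_j(\alpha_i,\gamma_t).
$$
Assume $p,\mu_0,\mu_1\in\mathcal H^s(L)$ with $L\ge1$. If treatment is unconfounded given the latent effects, the average treatment effect is
$$
\psi=n^{-1}\sum_{i,t}(\mu_1-\mu_0)(\alpha_i,\gamma_t).
$$

**Theorem 4.** In regime (II), and in particular for $N\asymp T$ and $s\ge d$, the minimax value of $E|\hat\psi-\psi|$ is of order $\log N/N$.

*Proof of the lower bound.* In the two hypotheses for regime (II), replace $(X,Y)$ by $(1\{X>0\},1\{Y>0\})$. This cannot increase total variation. Under $Q$, we have $p=\mu_0=\mu_1=1/2$ and $\psi=0$.

Under each alternative, $p,\mu_0,\mu_1$ are fixed smooth $[0,1]$-valued functions of $(g(\alpha,\gamma),\rho)$. By the chain rule, they satisfy the model conditions when $c_0$ is small.

The Gaussian pair $(X_{it},Y_{it})$ has correlation $\beta_1\le-\rho/2$ and bounded standardized means. The derivative of a bivariate normal orthant probability in the correlation is the density at the corner, which here is bounded below. So the two indicators have covariance at most $-c\rho$. This covariance equals $p(1-p)(\mu_1-\mu_0)$. Hence $\psi\le-c\rho$ under every alternative, and (6) gives the lower bound.

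*Proof of the upper bound.* We combine least squares with the standard doubly robust score.

A Hölder ball on $[0,1]^{2d}$ has a sup-norm $\epsilon$-net of log-cardinality at most $C\epsilon^{-2d/s}$ (Kolmogorov and Tikhomirov, 1959). Take a ball large enough to contain every possible $p$ and $p\mu_1$, put $\epsilon=N^{-1/2}$, and round the latent effects as in Section 2. Since $N^{1/\nu}\lesssim T$, this gives a deterministic set $\mathcal N$ of matrices with
$$
\log|\mathcal N|\le H:=CT\log N.
$$
It approximates the matrices of $p$ and $p\mu_1$ entrywise within $CN^{-1/2}$.

Let $R$ be either $(D_{it})$ or $(D_{it}Y_{it})$, with mean $v$. Let $\hat v$ be its least squares fit in $\mathcal N$, and let $v^*\in\mathcal N$ be nearest to $v$. Fix $x\ge1$. By Hoeffding's inequality and a union bound, with probability at least $1-Ce^{-x}$,
$$
\|\hat v-v\|_F^2\le\|v^*-v\|_F^2+2\langle R-v,\hat v-v^*\rangle\le CT+C\sqrt{xH}\,\|\hat v-v^*\|_F.
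$$
Hence $\|\hat v-v\|_F^2\le CxH$.

Truncate the first fit to $[1/4,3/4]$ to get $\hat p$. Divide the second fit by $\hat p$ and truncate to $[0,1]$ to get $\hat\mu$. Then
$$
\|\hat p-p\|_F+\|\hat\mu-\mu_1\|_F\le C\sqrt{xH}. \tag{10}
$$

For each of the at most $e^{2H}$ possible values $(\bar p,\bar\mu)$ of $(\hat p,\hat\mu)$, put
$$
\Upsilon(\bar p,\bar\mu)=\frac1n\sum_{i,t}\Big\{\bar\mu_{it}+\frac{D_{it}(Y_{it}-\bar\mu_{it})}{\bar p_{it}}\Big\}.
$$
The difference $\Upsilon(\bar p,\bar\mu)-\Upsilon(p,\mu_1)$ has mean $n^{-1}\sum(\bar p-p)(\bar\mu-\mu_1)/\bar p$. Its independent summands are bounded entrywise by $C(|\bar p-p|+|\bar\mu-\mu_1|)/n$. Hoeffding's inequality, a union bound and (10) give
$$
|\Upsilon(\hat p,\hat\mu)-\Upsilon(p,\mu_1)|\le CxH/n
$$
with probability at least $1-Ce^{-x}$.

Finally, $\Upsilon(p,\mu_1)$ is unbiased for $n^{-1}\sum\mu_1$ and has variance $O(1/n)$. The expected error is therefore $O(H/n+n^{-1/2})=O(\log N/N)$. Treat $\mu_0$ in the same way and subtract. ∎

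## 7. What is not settled

A logarithmic gap remains in regime (III) and at $s=d/4$. When $\kappa>1$ and $\kappa\ge4s/d$, we rule out the parametric rate but do not determine the minimax rate. Our estimators use exhaustive search, and we do not know whether polynomial-time methods attain the same rates. The lower bounds concern uniform performance, so they do not contradict the $\sqrt{NT}$ limit theorems proved under recoverability assumptions.
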